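\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\enc}{\mathsf{c}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Hardness of Coloring Partially Colorable Graphs\\ with Very Few Bad Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is $(1-\epsilon)$-partially $q$-colorable if it becomes $q$-colorable after deleting an $\epsilon$ fraction of its vertices. We show that coloring most vertices of such a graph requires a super-polylogarithmic number of colors, even when $\epsilon$ is smaller than every inverse polynomial in the number of colors.

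Precisely, let $\alpha,\beta>0$ satisfy $2\alpha+6\beta<1$. It is quasi-NP-hard to distinguish $n$-vertex graphs that are $(1-2^{-(\log n)^\beta})$-partially $4$-colorable from graphs whose independent sets have density at most $2^{-(\log n)^\alpha}$. With two colors in place of four, this problem is solvable in polynomial time. For two colors we prove the same lower bound with $\epsilon=(\log n)^{-\beta}$. Both reductions are deterministic and start from ordinary Label Cover.
\end{abstract}

\section{Introduction}

How many colors does an efficient algorithm need for a graph that is promised to be colorable with a few? For $3$-colorable graphs, all known algorithms use polynomially many, and it was shown only recently that no constant suffices \cite{OAI3col}. Ghoshal, Louis and Raychaudhury \cite{GLR19} studied this question when the promise may fail on a small set of vertices.

\begin{definition}[\cite{GLR19}]
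A graph $G=(V,E)$ is \emph{$(1-\epsilon)$-partially $q$-colorable} if some set of at least $(1-\epsilon)|V|$ vertices induces a $q$-colorable subgraph. The vertices outside this set are called \emph{bad}.
\end{definition}

An algorithm for such graphs discards some vertices and colors the rest. It is measured by the number of colors, and by the ratio between the number of discarded vertices and $\epsilon n$. For $q=3$, the algorithm of \cite{GLR19} achieves a constant ratio with $n^{1/4+\gamma}$ colors, for any fixed $\gamma>0$. For $q=2$, a ratio of $O(\sqrt{\log n})$ already brings the number of colors down to two \cite{ACMM05}.

One could hope for a similar tradeoff for every $q$, with both quantities polylogarithmic. In particular, few colors might suffice whenever the bad vertices are very rare. We show that this is false for $q\ge4$.

\subsection{Our Results}

A promise problem is \emph{quasi-NP-hard} if 3SAT reduces to it deterministically in time $2^{\poly(\log N)}$, where $N$ is the size of the formula. The following is our main result.

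\begin{theorem}\label{thm:four}
Fix $\alpha,\beta>0$ with $2\alpha+6\beta<1$. Given an $n$-vertex graph $G$, it is quasi-NP-hard to distinguish the following cases.
\begin{itemize}
\item[] \textbf{Yes:} $G$ is $(1-2^{-(\log n)^\beta})$-partially $4$-colorable.
\item[] \textbf{No:} Every independent set of $G$ has at most $2^{-(\log n)^\alpha}n$ vertices.
\end{itemize}
\end{theorem}

In the No case, coloring even half of the vertices takes $2^{(\log n)^\alpha-1}$ colors. Taking $\alpha=\beta$ therefore rules out any algorithm whose number of colors and ratio are both at most $2^{(\log n)^{1/8-\gamma}}$, unless NP has quasi-polynomial time algorithms. Taking $\beta>\alpha$ makes the fraction of bad vertices smaller than every inverse polynomial in the number of colors.

The algorithm of \cite{ACMM05} shows that with two colors the problem is easy once $\epsilon=o(1/\sqrt{\log n})$. Our reduction gives hardness when $\epsilon$ is a different power of $\log n$.

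\begin{theorem}\label{thm:two}
Theorem \ref{thm:four} also holds with the Yes case replaced by: $G$ is $(1-(\log n)^{-\beta})$-partially $2$-colorable.
\end{theorem}

So for every constant $\epsilon>0$, the partially $2$-colorable and partially $3$-colorable graphs considered in \cite{GLR19} require $2^{(\log n)^{1/2-\gamma}}$ colors. We point out that neither theorem gives hardness for exactly colorable graphs.

\subsection{Related Work}

\paragraph{Exactly colorable graphs.}
The best published bound that we know for $3$-colorable graphs is $O(n^{0.1537})$ colors \cite{DKYY26}. OpenAI \cite{OAI3col} proved that, for every fixed $\delta>0$, it is NP-hard to find an independent set of density $\delta$ in a $3$-colorable graph. Dinur and Shinkar \cite{DS10} had earlier obtained hardness for $(\log n)^c$ colors from a quantitative form of the $2$-to-$1$ conjecture. Lower bounds of the form $2^{(\log n)^{c}}$ are known for hypergraphs \cite{KS17}.

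\paragraph{Partially colorable graphs.}
For constant $\epsilon$ and $\delta$, Bansal and Khot \cite{BK09} derived from the Unique Games Conjecture that it is hard to find an independent set of density $\delta$ in a $(1-\epsilon)$-partially $2$-colorable graph. That conjecture has since been proved \cite{OAIugc}. Earlier unconditional results for partially $3$-colorable graphs appear in \cite{DKPS10,HMS23}. All of these concern constant parameters.

\paragraph{Vertex Cover.}
The work closest to ours is OpenAI's direct proof of factor-two hardness for Vertex Cover \cite{OAIvc}. Three features of our reduction appear there. An independent Label Cover constraint is placed on each pair of blocks. Adjacency is defined by a norm that ranges over compatible labels. Labels are decoded from the gradient of the distance to an independent set. That reduction has a weight for each local label, so its size is doubly exponential in the number of blocks, and its soundness rests on a variance estimate. To reach our parameters we need a short code, an analysis that handles exponentially small sets, and a new way to color the graph in the Yes case.

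\subsection{Discussion and Proof Overview}

{\bf The reduction}: A vertex consists of a tuple of Label Cover constraints, distributed among $k$ blocks, and a matrix $X$. A labeling $\omega$ of the blocks is encoded by a unit vector $\enc(\omega)$, and gives the vertex the value $y=X\enc(\omega)\in\R^D$. Erasing a few blocks barely moves $\enc(\omega)$, whereas labelings that differ on many blocks have nearly orthogonal encodings. Two vertices are adjacent if their constraints agree after a few blocks are erased, and their values satisfy $y'\approx Ty$ under every valid labeling of the remaining blocks. Here $T$ is a fixed orthogonal map.

{\bf Soundness}: An independent set of density $2^{-t}$ can be transported to the uniform measure by a displacement of length $O(\sqrt t)$. For each choice of erased blocks, independence forces this displacement to correlate with the encoding of a valid labeling. A short vector correlates with few nearly orthogonal vectors, so many of these labelings must almost coincide. Comparing one labeling that ignores block $i$ with another that ignores block $j$ then yields a Label Cover strategy. The only exponential loss is in the Label Cover value, which parallel repetition makes exponentially small.

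{\bf Four colors}: When $D=1$ and $Ty=-y$, we color by the sign of $y$ and discard the vertices with $y\approx0$. This loses an inverse polylogarithmic fraction of the vertices. Independent copies of $y$ reduce the loss, but each copy needs new colors.

We instead let $T$ negate the coordinates and also shift them cyclically. From $y$ we build a curve in $\R^3$ that avoids the origin, in such a way that $T$ negates the curve and advances it by one step. The curve stands still at most steps, and moves a bounded distance at the others. Reading it at a fixed time would fail whenever that time is a moving step. So we read it at its \emph{average arc length}. A shift advances this point by only the average length of a step, which is small except with probability exponentially small in $D$. Adjacent vertices thus receive nearly antipodal points of $\R^3$, and the four faces of a tetrahedron tell them apart.

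Using a shift to save colors is in the spirit of Cole and Vishkin \cite{CV86}. The difference is that our coloring must survive a perturbation of every coordinate.

\section{Preliminaries}

Logarithms are to base two. We write $\norm{\cdot}$ for the Euclidean norm of a vector and the Frobenius norm of a matrix, and $\norm{\cdot}_1$ for the $\ell_1$ norm.

\paragraph{Label Cover.}
An instance $\mathcal L$ has left and right variables, an alphabet $\Sigma$, and a multiset $\mathcal E$ of constraints. A constraint has a left endpoint, a right endpoint and a map $\pi:\Sigma\to\Sigma$. It is satisfied if $\pi$ sends the symbol of the left endpoint to that of the right endpoint. Let $\val(\mathcal L)$ be the largest fraction of constraints satisfied by an assignment.

\begin{theorem}[\cite{ALMSS98,AS98,Raz98}]\label{thm:lc}
There is an integer $C$ such that, given a 3CNF formula of size $N$ and an integer $R\ge1$, one can construct in time $N^{O(R)}$ an instance $\mathcal L$ with $|\mathcal E|\le N^{CR}$ and $|\Sigma|\le2^{CR}$. Its value is $1$ if the formula is satisfiable, and at most $2^{-R}$ otherwise.
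\end{theorem}

\paragraph{Gaussian interpolation.}
Let $h(p)=p\sqrt{2\ln(1/p)}$, with $h(0)=0$. This function is concave and at most $1$ on $[0,1]$. The next lemma is a form of the Maurey--Pisier argument \cite{Pisier86}. What matters to us is that the vector field does not depend on $F$.

\begin{lemma}\label{lem:transport}
Let $Z$ be a standard Gaussian vector and let $\theta$ be an independent uniform element of $[0,\pi/2]$. For every measurable set $B$ there is a vector field $v_B(\theta,z)$ with $\norm{v_B}\le1$ and $\E\norm{v_B(\theta,Z)}\le h(\Pr[Z\in B])$ such that, for every Lipschitz function $F$,
\[
\E\big[\mathbf 1_B(Z)\,(\E F-F(Z))\big]=\frac\pi2\,\E\big\langle\nabla F(Z),v_B(\theta,Z)\big\rangle .
\]
\end{lemma}

\begin{proof}
Let $\Gamma,\Gamma'$ be independent standard Gaussian vectors. For each $\theta$, so are $Z_\theta=\Gamma\cos\theta+\Gamma'\sin\theta$ and $Z'_\theta=-\Gamma\sin\theta+\Gamma'\cos\theta$, and we have $\Gamma=Z_\theta\cos\theta-Z'_\theta\sin\theta$. By the theorems of Rademacher and Fubini, almost surely
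\[
F(\Gamma')-F(\Gamma)=\int_0^{\pi/2}\langle\nabla F(Z_\theta),Z'_\theta\rangle\,d\theta .
\]
Multiplying by $\mathbf 1_B(\Gamma)$ and taking expectations gives the identity, with
\[
v_B(\theta,z)=\E_{Z'}\big[\mathbf 1_B(z\cos\theta-Z'\sin\theta)\,Z'\big].
\]
Fix $\theta$ and $z$, and let $p$ be the probability of the event in this indicator. Suppose $v_B\ne0$, and put $s=\norm{v_B}/p$. Jensen's inequality for $\exp\langle v_B/p,Z'\rangle$, conditioned on the event, gives $e^{s^2}\le e^{s^2/2}/p$. Hence $\norm{v_B}\le h(p)$. The average of $p$ is $\Pr[Z\in B]$, so both bounds follow from the properties of $h$.
\end{proof}

\paragraph{A short code.}
Call two words in $\Lambda^k$ \emph{close} if they differ in at most $k/8$ places, and \emph{far} otherwise. We prove the following lemma in Appendix \ref{sec:code}.

\begin{lemma}\label{lem:code}
There is an integer $C_0\ge1$ with the following property. Let $\Lambda$ be a finite set, and let $k,\ell\ge2$ and $H\ge\max(k^2,k\log|\Lambda|)$ be integers. Put $d=\lceil8\ln(6\ell^2)\rceil$ and $m=\ell H+2k\ell^2$. In time $2^{\poly(m)}$ one can deterministically construct a map $\enc:\Lambda^k\to\{\pm1/\sqrt m\}^m$ such that:
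\begin{enumerate}
\item[(a)] If $\omega,\omega'$ differ in at most $M$ places, then $\norm{\enc(\omega)-\enc(\omega')}^2\le24dM/k$.
\item[(b)] If $\omega_1,\dots,\omega_\ell$ are pairwise far, then $\sum_j\norm{W\enc(\omega_j)}^2\le C_0\norm W^2$ for every matrix $W$ with $m$ columns.
\end{enumerate}
\end{lemma}

\section{The Reduction}

Let $T$ be the \emph{negated cyclic shift} on $\R^D$, given by $(Ty)_i=-y_{i+1}$ with indices modulo $D$. In this section we reduce both theorems to a question about $T$.

\begin{definition}
Let $\mathcal G\subseteq\R^D$. A map $\chi:\mathcal G\to[q]$ is a \emph{$\rho$-robust $q$-coloring} if $\chi(y)\ne\chi(y')$ whenever $y,y'\in\mathcal G$ and $\norm{y'-Ty}\le\rho$. This includes the case $y'=y$.
\end{definition}

\begin{definition}
A random vector $Y\in\R^D$ is \emph{$\eta$-smooth} if its coordinates are independent and identically distributed, with mean $0$ and variance at most $1$, and
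\[
\Pr\big[|Y_1+\dots+Y_J|\le s\big]\le4(s+\eta)/\sqrt J\qquad\text{for all }1\le J\le D\text{ and }s\ge0 .
\]
\end{definition}

\begin{proposition}\label{prop:main}
Suppose we are given a 3CNF formula of size $N$ and positive integers $D,w,t,1/\eta$ with $t\ge\log N$. In time $2^{\poly(Dwt/\eta)}$ one can deterministically construct an $n$-vertex graph $G$ with
\[
\log n=\tilde O\big(D(D+w)^2t^2\eta^{-6}\big),
\]
where $\tilde O$ hides factors polylogarithmic in $Dwt/\eta$. For some $\eta$-smooth vector $Y$, the following hold.
\begin{enumerate}
\item[(i)] If the formula is satisfiable and $\mathcal G\subseteq\R^D$ has a $3\eta$-robust $q$-coloring, then $G$ is $(1-\epsilon)$-partially $q$-colorable for $\epsilon=2^{-w}+\Pr[Y\notin\mathcal G]$.
\item[(ii)] If the formula is unsatisfiable, then every independent set of $G$ has at most $2^{1-t}n$ vertices.
\end{enumerate}
\end{proposition}

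\subsection{Construction of the graph}

\paragraph{Parameters.}
Set $\ell=2^{13}C_0t/\eta^2$, $M=\lceil2\log\ell\rceil$ and $d=\lceil8\ln(6\ell^2)\rceil$. Let $k$ be the least positive integer with
\begin{equation}\label{eq:k}
k\ge96\,dM\,(D+w+M\log k)/\eta^2 .
\end{equation}
Let $\mathcal L$ be the instance from Theorem \ref{thm:lc} with $R=t+\lceil(2M+3)\log k\rceil$. Put $\Lambda=\Sigma^{k-1}\cup\{\bot\}$ and $H=CRk^2$, and take $m$ and $\enc$ from Lemma \ref{lem:code}. Finally, divide $[-1,1]$ into $Q=4Dm/\eta$ equal intervals, and let $\mathcal Q$ be the set of their midpoints.

\paragraph{Frames and views.}
We call the elements of $[k]$ \emph{blocks}. A \emph{frame} $e$ assigns a constraint $e_{ij}\in\mathcal E$ to each unordered pair of distinct blocks. The smaller block of the pair holds the left endpoint of $e_{ij}$, and the larger holds the right endpoint. Each block thus holds $k-1$ endpoints. We read an element of $\Sigma^{k-1}$ as one symbol for each of them, with repeated variables treated separately.

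Throughout, $S$ denotes an $M$-element subset of $[k]$. The \emph{view} $e|S$ is what remains of $e$ when the blocks in $S$ are erased. It consists of $S$, the constraints $e_{ij}$ with $i,j\notin S$, and, for $i\notin S$ and $j\in S$, the endpoint of $e_{ij}$ held by $i$.

A word $\omega\in\Lambda^k$ is \emph{valid} for this view if $\omega(i)=\bot$ exactly when $i\in S$, and $\omega(i),\omega(j)$ satisfy $e_{ij}$ for all distinct $i,j\notin S$. Valid words exist, because each symbol takes part in at most one constraint. For a view $P$ and a matrix $X\in\R^{D\times m}$, define the seminorm
\[
\norm X_P=\max\big\{\norm{X\enc(\omega)}:\ \omega\text{ is valid for }P\big\}.
\]
Note that $\norm{TX}_P=\norm X_P\le\norm X$.

\paragraph{Vertices and edges.}
The vertices of $G$ are the pairs $(e,X)$, where $e$ is a frame and $X\in\mathcal Q^{D\times m}$. We write $(e,X)\to(e',X')$ if, for some $S$,
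\[
e|S=e'|S\qquad\text{and}\qquad\norm{X'-TX}_{e|S}\le\eta .
\]
A vertex $u$ is \emph{looped} if $u\to u$. Distinct vertices $u,u'$ are adjacent if $u\to u'$, or $u'\to u$, or both are looped.

\paragraph{Size.}
We have $k=\tilde O((D+w)/\eta^2)$ and $R=\tilde O(t)$. Since $\ell=O(Rk)$, we also have $m=O(\ell Rk^2)$. Using $\log N\le\ell$, we get
\[
\log n\le CRk^2\log N+Dm\log Q=\tilde O(D\ell Rk^2),
\]
which is the claimed bound. Adjacency is decided by enumerating the sets $S$ and the at most $2^H$ words, and comparing squared norms, which are rational. The running time follows.

\subsection{Completeness}

Fix an assignment that satisfies all of $\mathcal L$. For a frame $e$, let $\sigma_e\in\Lambda^k$ be the word that it induces. Let $\sigma_{e|S}$ be the same word with $\bot$ on $S$. This word depends only on the view $e|S$ and is valid for it. Define $y(e,X)=X\enc(\sigma_e)$, and let $Y$ be the value of $y$ at a uniformly random vertex.

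The set $\mathcal Q$ is symmetric. So for every $e$, the coordinates of $Y$ are independent, and each is distributed as $m^{-1/2}$ times a sum of $m$ independent uniform elements of $\mathcal Q$. These elements are bounded by $1$ and have variance between $1/4$ and $1/3$. The Berry--Esseen theorem gives
\[
\Pr\big[|Y_1+\dots+Y_J|\le s\big]\le\frac{2s}{\sqrt J}+\frac4{\sqrt{Jm}} .
\]
As $m\ge\eta^{-2}$, the vector $Y$ is $\eta$-smooth.

Call a vertex $(e,X)$ \emph{steady} if $\norm{X\enc(\sigma_e)-X\enc(\sigma_{e|S})}\le\eta$ for every $S$.

\begin{claim}\label{cl:steady}
All but a $2^{-w}$ fraction of the vertices are steady.
\end{claim}

\begin{proof}
Fix $e$ and $S$, and put $\nu=24dM/k$. The vector $\xi=X(\enc(\sigma_e)-\enc(\sigma_{e|S}))$ has independent coordinates. By Lemma \ref{lem:code}(a) and Hoeffding's lemma, $\E\exp(s\xi_i)\le\exp(s^2\nu/2)$ for all real $s$. Averaging over a centered Gaussian $s$ of variance $1/(2\nu)$ gives $\E\exp(\xi_i^2/(4\nu))\le\sqrt2$. By Markov's inequality and \eqref{eq:k},
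\[
\Pr\big[\norm\xi>\eta\big]\le2^{D/2}\exp\big(-\eta^2/(4\nu)\big)\le2^{-w}k^{-M}.
\]
A union bound over $S$ proves the claim.
\end{proof}

Let $\chi$ be a $3\eta$-robust $q$-coloring of $\mathcal G$. Give the color $\chi(y(u))$ to every steady vertex $u$ with $y(u)\in\mathcal G$. Suppose that $u,u'$ are colored and that $u\to u'$ through a view $P$. Applying the definition of the arrow to the valid word $\sigma_P$, and using steadiness at both ends, we obtain $\norm{y(u')-Ty(u)}\le3\eta$. Hence $u$ and $u'$ have different colors. In particular, no colored vertex is looped. The coloring is therefore proper, and Claim \ref{cl:steady} gives part (i) of Proposition \ref{prop:main}.

\subsection{Soundness}

Suppose now that $\val(\mathcal L)\le2^{-R}$. A \emph{strategy} chooses a valid word $\omega_P$ for every view $P$. We first show that, under any strategy, different views of a typical frame receive very different words.

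Call a frame $e$ \emph{exceptional} for a strategy if there are sets $S,S'$ and blocks $i\in S'\setminus S$ and $j\in S\setminus S'$ such that $\omega_{e|S}(i)$ and $\omega_{e|S'}(j)$ satisfy $e_{ij}$.

\begin{claim}[Few exceptional frames]\label{cl:rare}
For every strategy, the fraction of exceptional frames is at most $2^{-t}/k$.
\end{claim}

\begin{proof}
Fix $S,S',i,j$ as above, and fix every constraint of the frame except $e_{ij}$. Then $e|S$ depends only on the endpoint of $e_{ij}$ held by $i$, and $e|S'$ depends only on the other endpoint. The two symbols in question therefore come from an assignment to $\mathcal L$, so they satisfy a random $e_{ij}$ with probability at most $2^{-R}$. There are at most $k^{2M+2}$ choices of $S,S',i,j$, and $k^{2M+2}2^{-R}\le2^{-t}/k$.
\end{proof}

\begin{claim}[Instability]\label{cl:unstable}
If $e$ is not exceptional, then for every $S_0$ and a uniformly random $S$, the word $\omega_{e|S}$ is close to $\omega_{e|S_0}$ with probability at most $2^{-M}$.
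\end{claim}

\begin{proof}
Write $\omega_0=\omega_{e|S_0}$. Let $U$ be the union of all $S$ for which $\omega_{e|S}$ is close to $\omega_0$, and put $U'=U\setminus S_0$. For each $j\in U'$, fix such a set $S_j$ containing $j$. For distinct $i,j\in U'$, draw an arc from $j$ to $i$ if $\omega_{e|S_j}(i)\ne\omega_0(i)$. All out-degrees are at most $k/8$.

Suppose that some pair $i,j$ has no arc in either direction. Then $\omega_{e|S_j}(i)=\omega_0(i)\ne\bot$, so $i\notin S_j$, and similarly $j\notin S_i$. Since $\omega_0$ is valid, $\omega_{e|S_j}(i)$ and $\omega_{e|S_i}(j)$ satisfy $e_{ij}$. This would make $e$ exceptional.

Hence $\binom{|U'|}2\le|U'|k/8$, and so $|U|\le k/4+1+M\le k/2$. A random $S$ lies inside $U$ with probability at most $2^{-M}$.
\end{proof}

Put $\kappa=\sqrt{C_0/\ell}$.

\begin{claim}\label{cl:small}
If $e$ is not exceptional, then $\E_S\norm{W\enc(\omega_{e|S})}\le2\kappa\norm W$ for every $W\in\R^{D\times m}$.
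\end{claim}

\begin{proof}
Call a word $\omega$ \emph{heavy} if $\norm{W\enc(\omega)}>\kappa\norm W$. Among the heavy words of the form $\omega_{e|S}$, take a maximal family of pairwise far words. By Lemma \ref{lem:code}(b), it has fewer than $\ell$ members. Every heavy $\omega_{e|S}$ is close to one of them. By Claim \ref{cl:unstable}, the word $\omega_{e|S}$ is therefore heavy with probability at most $\ell2^{-M}\le1/\ell\le\kappa$. The claim follows because $\norm{W\enc(\omega)}\le\norm W$ for every $\omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}(ii)]
An independent set contains at most one looped vertex, and $n\ge2^t$. It is therefore enough to rule out an independent set $I$ that has no looped vertex and has density $\delta\ge2^{-t}$. There is no arrow between any two vertices of such a set, equal or not.

{\bf Distance functions.}
For a view $P$, let $\mathcal A_P$ be the set of all $X$ such that $(e,X)\in I$ for some frame $e$ having $P$ as a view. If $\mathcal A_P$ is nonempty, define
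\[
f_P(x)=\min_{X\in\mathcal A_P}\norm{x-X}_P\qquad(x\in\R^{D\times m}).
\]
Otherwise put $f_P=0$. Any $X,X'\in\mathcal A_P$ satisfy $\norm{X'-TX}_P>\eta$. So when $\mathcal A_P\ne\emptyset$, the triangle inequality gives
\begin{equation}\label{eq:sep}
f_P(x)+f_P(Tx)>\eta\qquad\text{for all }x.
\end{equation}

Let $\psi(s)=\operatorname{erf}(s/\sqrt2)$, applied entrywise to matrices, and note that $0<\psi'<1$. If $Z$ is a standard Gaussian $D\times m$ matrix, then $\psi(Z)$ is uniform on $[-1,1]^{D\times m}$. Put $F_P=f_P\circ\psi$. For a frame $e$, let $B_e$ be the set of $z$ such that $\psi(z)$ rounds to a grid matrix $X$ with $(e,X)\in I$. Then $\E_e\Pr[Z\in B_e]=\delta$.

Suppose $B_e\ne\emptyset$, and let $P=e|S$. The map $T$ preserves the uniform measure on the cube, so \eqref{eq:sep} gives $\E F_P\ge\eta/2$. On $B_e$ we have $F_P\le\sqrt{Dm}/Q\le\eta/4$. By Lemma \ref{lem:transport},
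\begin{equation}\label{eq:lower}
\frac\eta4\Pr[Z\in B_e]\le\frac\pi2\,\E_{\theta,Z}\big\langle\nabla F_{e|S}(Z),\,v_{B_e}(\theta,Z)\big\rangle .
\end{equation}
This also holds when $B_e=\emptyset$, as both sides then vanish.

{\bf Gradients give strategies.}
At every point $z$, the function $F_P$ agrees with one of the finitely many Lipschitz functions $z\mapsto\norm{(\psi(z)-X)\enc(\omega)}$, where $X\in\mathcal A_P$ and $\omega$ is valid for $P$. Let $\omega_P^z$ be the word of the first such function in some fixed order. If $\mathcal A_P=\emptyset$, let it be any fixed valid word. Two Lipschitz functions have equal gradients almost everywhere on the set where they agree. Hence, for almost every $z$ and every matrix $v$,
\begin{equation}\label{eq:grad}
|\langle\nabla F_P(z),v\rangle|\le\norm{(\psi'(z)\odot v)\,\enc(\omega_P^z)},
\end{equation}
where $\odot$ is the entrywise product. For each fixed $z$, the map $P\mapsto\omega_P^z$ is a strategy.

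{\bf Combining the bounds.}
The matrix $W=\psi'(z)\odot v_{B_e}(\theta,z)$ does not depend on $S$, and $\norm W\le\norm{v_{B_e}(\theta,z)}\le1$. Average \eqref{eq:lower} over $e$ and $S$, and apply \eqref{eq:grad}. For each $z$, use Claim \ref{cl:small} on the frames that are not exceptional for $\omega^z$, and Claim \ref{cl:rare} on the others. By concavity of $h$,
\[
\frac{\eta\delta}4\le\frac\pi2\Big(2\kappa\,\E_{e,\theta,Z}\norm{v_{B_e}(\theta,Z)}+\frac{2^{-t}}k\Big)
\le\pi\kappa\,h(\delta)+\frac{\pi\delta}{2k}.
\]
We have $h(\delta)\le\delta\sqrt{2t}$, $\kappa\sqrt{2t}=\eta/64$ and $k\ge96/\eta$. The right side is therefore at most $(\pi/64+\pi/192)\eta\delta<\eta\delta/4$, which is a contradiction.
\end{proof}

\section{Hardness of Partial 4-Coloring}

In this section we prove Theorem \ref{thm:four}. The main step is the following lemma, in which $J=10^8$.

\begin{lemma}\label{lem:four}
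For every $D>J$ there is a set $\mathcal G\subseteq\R^D$ that has a $\frac{3}{20J\sqrt D}$-robust $4$-coloring, and satisfies
\[
\Pr[Y\notin\mathcal G]\le\exp\Big(-\frac D{288(J+1)^2}\Big)
\]
for every $\eta$-smooth vector $Y$ with $\eta\le1$.
\end{lemma}

\subsection{A robust 4-coloring}

\paragraph{The curve.}
Extend $y\in\R^D$ periodically. For integers $i\ge0$, define
\[
s_i=y_i+\dots+y_{i+J-1},\qquad x_i=\max\big(-1,\min(1,s_i/10)\big),\qquad p_i=\big(x_i,\ (-1)^i(1-|x_i|),\ 0\big).
\]
Then $\norm{p_i}_1=1$. Put $\lambda_i=\norm{p_{i+1}-p_i}_1\le2$. We join consecutive points by a detour through the third dimension:
\[
\gamma_y(i+r)=(1-r)p_i+rp_{i+1}+\big(0,\ 0,\ (-1)^i\lambda_i\min(r,1-r)\big)\qquad(0\le r\le1).
\]
The first two coordinates of this point have $\ell_1$ norm at least $1-\lambda_i\min(r,1-r)$. Moreover, $x_i(Ty)=-x_{i+1}(y)$, which gives $p_i(Ty)=-p_{i+1}(y)$ and $\lambda_i(Ty)=\lambda_{i+1}(y)$. Hence, for all $\tau\ge0$,
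\begin{equation}\label{eq:curve}
\norm{\gamma_y(\tau)}_1\ge1\qquad\text{and}\qquad\gamma_{Ty}(\tau)=-\gamma_y(\tau+1).
\end{equation}

Let $A_y(\tau)$ be the $\ell_1$ length of $\gamma_y$ on $[0,\tau]$. This function has slope $2\lambda_i$ on $[i,i+1]$, and
\begin{equation}\label{eq:length}
\norm{\gamma_y(\tau)-\gamma_y(\tau')}_1\le|A_y(\tau)-A_y(\tau')|.
\end{equation}
Put $\bar A_y=\frac1D\sum_{i=0}^{D-1}A_y(i)$. By continuity there is a time $\tau_y\in[0,D-1]$ with $A_y(\tau_y)=\bar A_y$. Define
\[
\Phi(y)=\gamma_y(\tau_y).
\]
By \eqref{eq:length}, this point does not depend on the choice of $\tau_y$.

\begin{claim}[Shifting]\label{cl:shift}
$\norm{\Phi(Ty)+\Phi(y)}_1\le A_y(D)/D$.
\end{claim}

\begin{proof}
By \eqref{eq:curve}, we have $A_{Ty}(\tau)=A_y(\tau+1)-A_y(1)$. Therefore
\[
A_y(\tau_{Ty}+1)=\frac1D\sum_{i=1}^DA_y(i)=\bar A_y+\frac{A_y(D)}D .
\]
Since $\Phi(Ty)=-\gamma_y(\tau_{Ty}+1)$, the claim follows from \eqref{eq:length}.
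\end{proof}

\begin{claim}[Perturbing]\label{cl:lip}
$\norm{\Phi(y)-\Phi(y')}_1\le2J\norm{y-y'}_1$ for all $y,y'\in\R^D$.
\end{claim}

\begin{proof}
Let $\Delta=\sum_{i=0}^{D-1}\norm{p_i(y)-p_i(y')}_1$. Each coordinate of $y$ occurs in $J$ of the sums $s_0,\dots,s_{D-1}$, so $\Delta\le(J/5)\norm{y-y'}_1$. Also $\sum_{i=0}^{D-2}|\lambda_i(y)-\lambda_i(y')|\le2\Delta$. Thus, for every $\tau\in[0,D-1]$,
\[
\norm{\gamma_y(\tau)-\gamma_{y'}(\tau)}_1\le2\Delta\qquad\text{and}\qquad|A_y(\tau)-A_{y'}(\tau)|\le4\Delta .
\]
It follows that $|\bar A_y-\bar A_{y'}|\le4\Delta$, and hence that $|A_{y'}(\tau_y)-A_{y'}(\tau_{y'})|\le8\Delta$. By \eqref{eq:length},
\[
\norm{\Phi(y)-\Phi(y')}_1\le\norm{\gamma_y(\tau_y)-\gamma_{y'}(\tau_y)}_1+\norm{\gamma_{y'}(\tau_y)-\gamma_{y'}(\tau_{y'})}_1\le10\Delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:four}]
Let $\mathcal G$ be the set of $y$ for which at most $D/12$ of the numbers $\lambda_0,\dots,\lambda_{D-1}$ are nonzero. Every $y\in\mathcal G$ has $A_y(D)\le D/3$.

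{\bf The measure of $\mathcal G$.}
If $s_i$ and $s_{i+1}$ are both at least $10$, or both at most $-10$, then $\lambda_i=0$. So $\lambda_i\ne0$ requires $|s_i|<10$, or $|s_{i+1}|<10$, or $|y_{i+J}-y_i|\ge20$. By smoothness and Chebyshev's inequality,
\[
\Pr[\lambda_i(Y)\ne0]\le2\cdot\frac{44}{\sqrt J}+\frac2{400}<\frac1{24}.
\]
Each coordinate of $Y$ affects at most $J+1$ of $\lambda_0,\dots,\lambda_{D-1}$. McDiarmid's bounded differences inequality now gives
\[
\Pr[Y\notin\mathcal G]\le\exp\Big(-\frac{2(D/24)^2}{D(J+1)^2}\Big)=\exp\Big(-\frac D{288(J+1)^2}\Big).
\]

{\bf The coloring.}
Let $g_1,\dots,g_4$ be the vectors in $\{\pm1\}^3$ with an even number of negative entries. They sum to zero, and $\max_j|\langle g_j,p\rangle|=\norm p_1$ for all $p\in\R^3$. Hence $\max_j\langle g_j,p\rangle\ge\norm p_1/3$. By \eqref{eq:curve}, we can choose for each $y$ a color $\chi(y)\in[4]$ with $\langle g_{\chi(y)},\Phi(y)\rangle\ge1/3$. Then $\chi(y)=\chi(y')$ implies $\norm{\Phi(y)+\Phi(y')}_1\ge2/3$.

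On the other hand, let $y\in\mathcal G$ and $\norm{y'-Ty}\le3/(20J\sqrt D)$, so that $\norm{y'-Ty}_1\le3/(20J)$. By Claims \ref{cl:shift} and \ref{cl:lip},
\[
\norm{\Phi(y)+\Phi(y')}_1\le\norm{\Phi(y)+\Phi(Ty)}_1+\norm{\Phi(y')-\Phi(Ty)}_1\le\frac13+\frac3{10}<\frac23 .
\]
Therefore $\chi(y)\ne\chi(y')$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:four}}

Given a formula of size $N$, let $L=(\log N)^{1/\alpha}$. Apply Proposition \ref{prop:main} with
\[
t=\lceil L^\alpha\rceil+1,\qquad w=\lceil L^\beta\rceil+1,\qquad D=288(J+1)^2w,\qquad1/\eta=\lceil20J\sqrt D\,\rceil .
\]
All of these are polylogarithmic in $N$, so the reduction takes quasi-polynomial time. Both $D$ and $\eta^{-2}$ are $O(w)$. Hence $\log n=\tilde O(t^2w^6)=L^{2\alpha+6\beta+o(1)}$, which is at most $L$ for large $N$.

If the formula is satisfiable, then Lemma \ref{lem:four} and Proposition \ref{prop:main}(i) show that $G$ is $(1-\epsilon)$-partially $4$-colorable with
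\[
\epsilon\le2^{-w}+e^{-w}\le2^{-L^\beta}\le2^{-(\log n)^\beta}.
\]
Otherwise, by Proposition \ref{prop:main}(ii), every independent set has density at most $2^{1-t}\le2^{-(\log n)^\alpha}$. \qed

\section{Hardness of Partial 2-Coloring}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Choose $L$ and $t$ as in the previous proof. Apply Proposition \ref{prop:main} with $D=1$, $1/\eta=13\lceil L^\beta\rceil$ and $w=\lceil\log(1/\eta)\rceil$. Then $\log n=\tilde O(t^2\eta^{-6})\le L$ for large $N$, and the No case follows as before.

Here $Ty=-y$, so the sign is a $3\eta$-robust $2$-coloring of $\mathcal G=\{y:|y|>2\eta\}$. Smoothness gives $\Pr[Y\notin\mathcal G]\le12\eta$. In the Yes case, the fraction of bad vertices is therefore at most $13\eta\le(\log n)^{-\beta}$.
\end{proof}

\section{Conclusion}

We have shown that partially $4$-colorable graphs require $2^{(\log n)^{\Omega(1)}}$ colors even when only a $2^{-(\log n)^{\Omega(1)}}$ fraction of their vertices is bad, unless NP has quasi-polynomial time algorithms.

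The main question left open is whether the bad vertices can be removed altogether. A union bound over all words would need $D$ to be of order $H\ge k^2$, whereas our coloring needs $k$ to exceed $D^2$. A different idea therefore seems necessary.

It is also open whether Theorem \ref{thm:four} holds with three colors. Our curve uses the third dimension to pass around the origin, and this is what costs the fourth color. Finally, we do not know whether the exponent $1/2$ that $\alpha$ approaches is optimal.

\appendix

\section{Proof of Lemma \ref{lem:code}}\label{sec:code}

Each coordinate of the code hashes a few sampled places of the word, as in locality-sensitive hashing \cite{IM98}. We use the Chernoff bound in the form $\Pr[\xi\ge s]\le2^{-s}$, valid when $\xi$ is a sum of independent indicators and $s\ge6\E\xi$. We also use the following fact.

\begin{fact}[{\cite[Theorem 4.4.5]{Ver18}}]\label{fact:matrix}
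There is a constant $C_1$ such that, for $\ell\le m$, an $m\times\ell$ matrix of independent uniform signs has operator norm at most $C_1\sqrt m$ with probability at least $1-2e^{-m}$.
\end{fact}

{\bf Sampling the places.}
Choose $K_1,\dots,K_m\in[k]^d$ independently and uniformly. We require two properties.
\begin{enumerate}
\item Each $i\in[k]$ occurs in at most $6dm/k$ of the tuples.
\item Each set of more than $k/8$ places is missed by at most $m/\ell^2$ of the tuples.
\end{enumerate}
The expected counts are at most $dm/k$ and $me^{-d/8}\le m/(6\ell^2)$ respectively. Since $m\ge k^2$ and $m\ge2k\ell^2$, the total failure probability is at most $k2^{-6k}+2^k2^{-2k}<1$. Fix tuples with both properties.

{\bf Hashing.}
Draw $\varphi_1,\dots,\varphi_m:\Lambda^d\to\{\pm1\}$ independently from an $\ell$-wise independent family, and set
\[
\enc(\omega)_r=\varphi_r(\omega|_{K_r})/\sqrt m .
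\]
By the first property, changing $M$ places of $\omega$ changes at most $6dmM/k$ coordinates. Each of them contributes at most $4/m$ to the squared distance, which proves (a).

For (b), fix pairwise far words $\omega_1,\dots,\omega_\ell$, and let $B$ be the sign matrix with columns $\sqrt m\,\enc(\omega_j)$. Call the entry $(r,j)$ \emph{repeated} if $\omega_j|_{K_r}=\omega_{j'}|_{K_r}$ for some $j'<j$. By the second property, at most $\binom\ell2m/\ell^2\le m/2$ entries are repeated. Replacing them by fresh random signs gives a matrix of independent uniform signs, within Frobenius distance $2\sqrt m$ of $B$. By Fact \ref{fact:matrix}, the operator norm of $B$ is at most $(C_1+2)\sqrt m$, except with probability $2e^{-m}$.

There are at most $2^{H\ell}\le2^m$ choices of the words, and $2^{m+1}e^{-m}<1$. So some choice of hash functions works for all of them. Applying the operator norm bound to each row of $W$ proves (b), with $C_0=\lceil(C_1+2)^2\rceil$.

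{\bf Finding the code.}
The standard construction from polynomials describes each $\varphi_r$ with $O(\ell d\log|\Lambda|+\ell)$ bits. The whole code therefore has a description of $\poly(m)$ bits. We try all descriptions, and for each one check (a) on all pairs of words and (b) on all $\ell$-tuples of pairwise far words. The latter check asks whether the integer matrix $C_0m\,\mathrm{Id}-B^{\mathsf T}B$ is positive semidefinite. The total time is $2^{\poly(m)}$. \qed

\end{document}
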